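\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\renewcommand{\phi}{\varphi}

\title[Blow-analyticity of subanalytic arc-analytic functions]
{Blow-analyticity of subanalytic arc-analytic functions
and its failure in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kurdyka conjectured that every subanalytic arc-analytic function becomes
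analytic after global blowings-up with nonsingular centers. We show that
this holds over compact sets in dimension at most three, and fails on
every real analytic manifold of dimension at least four. It also fails
for germs in five or more variables. The obstruction comes from analytic
completeness: a center containing a short arc must contain the whole
analytic continuation of that arc.
\end{abstract}
\maketitle

\section*{Introduction}

In the works of Kuo \cite{Kuo} on real singularities and of Kurdyka
\cite{Ku} on arc-symmetric sets, two enlargements of the class of real
analytic functions were introduced. A function is \emph{blow-analytic} if
it becomes analytic after a sequence of blowings-up
(cf.\ Definition~\ref{def:ba}), and \emph{arc-analytic} if its composition
with every analytic arc is analytic. A typical member of both classes is
\[
 f(x,y)=\frac{x^3}{x^2+y^2},\qquad f(0,0)=0,
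\]
which becomes analytic when the origin is blown up.

Blow-analytic functions are arc-analytic and have subanalytic graphs.
Bierstone and Milman \cite{BM2} proved the converse for functions
satisfying a polynomial equation with analytic coefficients. For a general
subanalytic arc-analytic function they obtained a weaker conclusion, which
uses many sequences of \emph{local} blowings-up, each center being defined
only on an open subset (see also Parusi\'nski \cite{Pa}). Kurdyka's
conjecture, which goes back to the mid-1980s, is that global blowings-up
always suffice; see \cite[Section 2.1]{KPau} and \cite[Section 1.2]{KPar}.
It is known for two variables. A proof for three variables was announced
by Kurdyka, Parusi\'nski and Paunescu in \cite{KPau}, but we have not found
it in print. An affirmative answer for globally subanalytic functions was
asserted in the third arXiv version of \cite{Ad}, but is not among the
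results announced in the fourth.

In this paper we settle the conjecture, as follows:
\begin{itemize}
\item It holds near every compact subset of a manifold of dimension at
most three (cf.\ Theorem~\ref{thm:three}).
\item It fails on every manifold of dimension at least four, even for a
function that is blow-analytic near each point
(cf.\ Theorem~\ref{thm:four}).
\item It fails for germs at the origin of $\R^n$ when $n\ge5$
(cf.\ Theorem~\ref{thm:germ}).
\end{itemize}
We also find a compact semianalytic arc-symmetric surface in $S^3$ on which
no nonzero subanalytic arc-analytic function vanishes
(cf.\ Corollary~\ref{cor:zero}). In contrast, arc-symmetric sets are zero
sets of such functions in the semialgebraic case \cite{AS} and in the
compact C-semianalytic case \cite{Ad}.

Our starting point is the work of Fujimori, Kawakami, Kokubu, Rossman,
Umehara, Yamada and Yang \cite{FKKRUYY} on catenoids in de Sitter space.
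They decide whether a set can be extended by continuing analytic arcs, and
they show that the image of a non-proper map, such as
$t\mapsto(t,e^{-1/t})$ $(t>0)$ or a dense line in a torus, can already be
``analytically complete''. We apply this to centers of blowings-up, which
are both analytically complete and closed. If a short arc on a surface has
a sufficiently non-proper continuation there, then any center containing
the arc contains the surface. We place two cross-caps in $S^4$ so that the
double segment of each is such an arc on the other. No center can contain
either segment, so neither cross-cap can ever be made nonsingular. Locally,
however, the two can be blown up one after the other, and this produces an
arc-analytic function vanishing exactly on their union.

The closest earlier construction is that of Bierstone and Parusi\'nski
\cite[Section 3]{BP}. They fold a circle onto a segment of an oscillating
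sine curve, in order to show that a proper real analytic map need not
acquire equidimensional fibers after global blowings-up. We borrow this
device. It does not by itself give a counterexample here, because the
non-analyticity locus of a subanalytic arc-analytic function is
arc-symmetric \cite{KPar} and so contains the continuation of any segment
in it. Blowing up two centers in opposite orders over two open sets is
Hironaka's idea (see \cite[Appendix B]{Ha}), and real analytic sets without
global equations go back to Cartan \cite{Ca}.

Section~1 fixes terminology and states the results we quote. Section~2
introduces interlocked maps and gives a criterion for a function not to be
blow-analytic. Section~3 contains the counterexamples, and Section~4
treats dimension three. A lemma on power series is proved in Appendix~A.

\section{Preliminaries}

All manifolds are real analytic, second countable and without boundary. An
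\emph{arc} is an analytic map defined on an open interval. A function is
called subanalytic if its graph is. We write $S(f)$ for the set of points
at which $f$ is not analytic.

A \emph{tower} over a manifold $M$ is a finite composition
$\sigma:N\to M$ of blowings-up whose centers are closed, nonsingular and
nowhere dense. It is proper and surjective, and $N$ is connected if $M$
is. The union $D_\sigma\subset M$ of the images of the centers is closed
and of measure zero, and $\sigma$ is an isomorphism over its complement.

\begin{Definition}\label{def:ba}
A function $f:M\to\R$ is \emph{blow-analytic near} a compact set $K$ if
$f\circ\sigma$ is analytic for some tower $\sigma$ over an open
neighborhood of $K$. It is \emph{blow-analytic} if this holds for every
compact $K\subset M$.
\end{Definition}

A function made analytic by a locally finite sequence of blowings-up is
blow-analytic in this sense, and for compact $M$ the two conditions are
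the same. By properness, every neighborhood of $\sigma^{-1}(K)$ contains
the inverse image of a neighborhood of $K$. Hence a tower over a
neighborhood of $\sigma^{-1}(K)$ can be composed with $\sigma$ after
shrinking, which we do without comment.

\begin{Definition}[\cite{FKKRUYY}, \cite{Ku}]
A subset $S$ of $M$ is \emph{analytically complete}, or
\emph{arc-symmetric}, if every arc sending a non-empty open subinterval
into $S$ lies entirely in $S$.
\end{Definition}

For example:
\begin{itemize}
\item A closed analytic subset is analytically complete. More precisely,
its inverse image under an arc is either the whole interval or a closed
discrete set.
\item The zero set of an arc-analytic function is analytically complete.
Hence two arc-analytic functions on a ball coincide if they agree on a
non-empty open subset.
\end{itemize}

Besides basic subanalytic geometry \cite{BM1}, we use the following
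results.
\begin{enumerate}
\item[(F1)] (Hironaka; see \cite[Theorem 1.10]{BM3}.) Let $\mc I$ be a
coherent ideal on $M$, not identically zero on any component, and let $K$
be compact. There is a tower over a neighborhood of $K$, with centers lying
over the zero set of $\mc I$, on which the pull-back of $\mc I$ is
invertible.
\item[(F2)] (Cartan \cite{Ca}, Grauert \cite{Gr}.) Every manifold $M$ has a
closed analytic embedding in a Euclidean space, and $H^1(M,\mc O_M)=0$.
Diffeomorphic compact manifolds are analytically diffeomorphic.
\item[(F3)] (\cite[Theorem 1.4]{BM2}.) If $f:M\to\R$ is subanalytic and
arc-analytic, there are a locally finite family of maps $\pi_j:M_j\to M$
and compact sets $K_j\subset M_j$ such that $\bigcup_j\pi_j(K_j)=M$, each
$f\circ\pi_j$ is analytic, and each $\pi_j$ is a finite composition of
local blowings-up. A local blowing-up is a blowing-up of an open subset,
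with nonsingular nowhere dense center, followed by the inclusion.
\item[(F4)] (\cite[Section 3, Theorem 3.1]{KPar}.) For such an $f$, the set
$S(f)$ is closed, subanalytic, of codimension at least two, and
analytically complete.
\end{enumerate}

\begin{Lemma}\label{lem:lift}
Let $\sigma:N\to M$ be a tower, and let $\psi:L\to M$ be an analytic map
with $\psi^{-1}(D_\sigma)$ nowhere dense. For each compact $K\subset L$
there are a tower $\tau$ over a neighborhood of $K$ and an analytic map
$\psi'$ with $\sigma\circ\psi'=\psi\circ\tau$. In particular, if
$f\circ\sigma$ is analytic, then $f\circ\psi$ is blow-analytic.
\end{Lemma}

\begin{proof}
The pull-back by $\psi$ of the ideal of the first center is nonzero on each
component of $L$. Make it invertible by (F1). The resulting map lifts to
the first blowing-up, by the universal property. Inverse images of closed
nowhere dense sets under towers are nowhere dense, so the lift satisfies
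the hypothesis for the rest of $\sigma$. We conclude by induction.
\end{proof}

The same proof shows that blowings-up of coherent ideals with nowhere dense
zero sets could be allowed in Definition~\ref{def:ba} without enlarging the
class.

\section{Interlocked maps}

In this section we isolate a property of a parametrized surface that no
tower can destroy.

\begin{Definition}
An arc in a $2$-dimensional manifold $\Sigma$ is \emph{wild} if no
subanalytic subset of $\Sigma$ of dimension at most one contains its image.
\end{Definition}

\begin{Example}\label{ex:wild}
We set
\begin{equation}\label{eq:phi}
 \phi(s):=\sin\frac1{s+1}\qquad(s>-1).
\end{equation}
The arc $(s,\phi(s))$ $(-1<s<1)$ is wild in any surface that contains a
neighborhood of the square $[-1,1]^2\subset\R^2$ as an open subset. Indeed,
a subanalytic set containing the arc meets each segment $[-1,1]\times\{c\}$
$(|c|\le1)$ in an infinite set, hence in a set containing an interval. It
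therefore has dimension two.
\end{Example}

For a nonzero coherent ideal $\mc I$ on a connected manifold, let
$\ord_q\mc I$ be the least order of vanishing at $q$ of an element of
$\mc I_q$. It is finite everywhere.

\begin{Lemma}\label{lem:wild}
Let $\gamma$ be a wild arc in a connected surface $\Sigma$.
\begin{enumerate}
\item If $Z\ne\Sigma$ is a closed analytic subset, then $\gamma^{-1}(Z)$ is
closed and discrete.
\item For any tower $\tau:\Sigma'\to\Sigma$, the arc $\gamma$ lifts to a
wild arc in $\Sigma'$.
\item Let $h:\Sigma\to N$ be analytic, with $N$ connected, and let
$\mc I\neq0$ be a coherent ideal on $N$. Then, for $s$ outside a closed
discrete set,
\[
 \ord_{h(\gamma(s))}\mc I=\min_{x\in\Sigma}\ord_{h(x)}\mc I .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
The set $Z$ is subanalytic of dimension at most one, so it does not contain
$\gamma$. This gives (1). A tower over a surface is a composition of
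blowings-up of discrete sets, through which any non-constant arc lifts. If
the lift lay in a subanalytic set $T$ of dimension at most one, then
$\gamma$ would lie in $\tau(T)$, which is a set of the same kind because
$\tau$ is proper. This gives (2). Finally, let $m$ be the minimum in (3).
The set $\{x\,;\,\ord_{h(x)}\mc I>m\}$ is locally defined by the
derivatives of order at most $m$ of generators of $\mc I$, composed with
$h$. So (1) applies to it.
\end{proof}

\begin{Definition}
Let $h:\Sigma\to N$ be an analytic map from a non-empty compact surface,
possibly disconnected, to a connected manifold. A point $q\in N$ is a
\emph{junction} of $h$ if $h^{-1}(q)$ meets every component of $\Sigma$ and
\[
 \sum_{x\in h^{-1}(q)}dh_x(T_x\Sigma)=T_qN .
\]
We call $h$ \emph{interlocked} if each component of $\Sigma$ carries a wild
arc $\gamma$ such that $h(\gamma(s))$ is a junction for all $s$ in some
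non-empty open interval.
\end{Definition}

\begin{Proposition}\label{prop:dense}
If $h:\Sigma\to N$ is interlocked and $\mc I\ne0$ is a coherent ideal on
$N$, then no component of $\Sigma$ is mapped into the zero set of $\mc I$.
\end{Proposition}

\begin{proof}
Let $m$ be the minimum of $\ord_{h(x)}\mc I$ over all of $\Sigma$. Applying
Lemma~\ref{lem:wild}\,(3) to a component on which it is attained, we find a
junction $q$ with $\ord_q\mc I=m$.

Suppose that $m\ge1$. Take a section $g$ of $\mc I$ near $q$ having order
$m$ at $q$, and a partial derivative $g_1$ of $g$ of order $m-1$ with
$(dg_1)_q\ne0$. At each point of $h(\Sigma)$ near $q$ the order of $g$ is at
least $m$, so $g_1\circ h$ vanishes near $h^{-1}(q)$. Then $(dg_1)_q$
annihilates $dh_x(T_x\Sigma)$ for all $x\in h^{-1}(q)$, which is impossible
at a junction. Hence $m=0$, and $q$ is not a zero of $\mc I$. The assertion
follows because $h^{-1}(q)$ meets every component.
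\end{proof}

\begin{Lemma}\label{lem:persist}
Let $h:\Sigma\to N$ be interlocked, and let $\beta:N'\to N$ be a blowing-up
with closed nonsingular nowhere dense center $C$. Then there are a tower
$\tau:\Sigma'\to\Sigma$ and an interlocked map $h':\Sigma'\to N'$ with
$\beta\circ h'=h\circ\tau$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:dense}, $h^{-1}(C)$ contains no component of
$\Sigma$. So (F1) and the universal property give $\tau$ and $h'$, with
$\tau$ an isomorphism over the complement of $h^{-1}(C)$. If $q\notin C$ is
a junction of $h$, then $\beta^{-1}(q)$ is a junction of $h'$. By
Lemma~\ref{lem:wild}, each of the given wild arcs lifts to a wild arc and
meets $h^{-1}(C)$ only for a closed discrete set of parameters. Hence $h'$
is interlocked.
\end{proof}

We now obtain our criterion.

\begin{Theorem}\label{thm:crit}
Let $h:\Sigma\to M$ be interlocked. If $f:M\to\R$ vanishes on $h(\Sigma)$
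and is blow-analytic near $h(\Sigma)$, then $f$ vanishes on a neighborhood
of $h(\Sigma)$.
\end{Theorem}

\begin{proof}
The set $h(\Sigma)$ is connected, since a junction exists. So we can take a
tower $\sigma:N\to U$ over a connected neighborhood $U$ of it, with
$f\circ\sigma$ analytic. Repeated use of Lemma~\ref{lem:persist} gives an
interlocked map into $N$ on whose image $f\circ\sigma$ vanishes. By
Proposition~\ref{prop:dense}, the ideal generated by $f\circ\sigma$ is
zero. Thus $f=0$ on $U$.
\end{proof}

\section{Counterexamples in dimensions at least four}

In this section we construct an interlocked map into $S^4$ whose image is
the zero set of a subanalytic arc-analytic function.

\subsection{A plane and a twisted cross-cap}

We use coordinates $(s,t,u,v)$ on $\R^4$. In $S^4=\R^4\cup\{\infty\}$ we
consider the $2$-sphere $P:=\{u=v=0\}\cup\{\infty\}$. With $\phi$ as in
\eqref{eq:phi}, we define $w:\R P^2\to\R^4$ by
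\[
 w([x:y:z]):=\bigl(x^2+2z^2,\ \phi(x^2+2z^2),\ xz,\ yz\bigr)
 \qquad(x^2+y^2+z^2=1),
\]
and denote its image by $W$. The set $w^{-1}(P)$ consists of the line
$\{z=0\}$ and the point $[0:0:1]$. Their images are, respectively,
\[
 I:=\{(s,\phi(s),0,0)\,;\,0\le s\le1\},\qquad p:=(2,\phi(2),0,0).
\]

\begin{Lemma}\label{lem:model}
The map $w$ has the following properties:
\begin{enumerate}
\item It embeds $\{z\ne0\}$ as the closed submanifold $W\setminus I$ of
$S^4\setminus I$, which meets $P$ only at $p$, and transversally.
\item If $q=(s,\phi(s),0,0)$ with $0<s<1$, then $T_qP$ and the images of
$dw$ at the points of $w^{-1}(q)$ span $\R^4$.
\item In the blowing-up of $S^4$ along $P$, the closure $\widetilde W$ of
the inverse image of $W\setminus P$ is a compact nonsingular surface.
\end{enumerate}
\end{Lemma}

\begin{proof}
Writing $(u,v)=r(\cos\theta,\sin\theta)$, with $(r,\theta)$ identified with
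$(-r,\theta+\pi)$, we get local coordinates $(s,t,r,\theta)$ on the
blowing-up. We put
\[
 (x,y,z)=(\cos\eta\cos\theta,\ \cos\eta\sin\theta,\ \sin\eta),
 \qquad c:=\cos^2\theta .
\]
Then $w$ is given by $t=\phi(s)$ and
\[
 s=\frac{2+c}2-\frac{2-c}2\cos2\eta,\qquad r=\frac12\sin2\eta .
\]
For fixed $\theta$, the point $(s,r)$ runs regularly once around an ellipse
as $\eta$ runs over $\R/\pi\mathbf Z$. Hence
\[
 \widetilde W=\Bigl\{t=\phi(s),\
 \Bigl(\frac{2s-2-c}{2-c}\Bigr)^2+4r^2=1\Bigr\},
\]
which proves (3). The same formulas show that $w$ is an injective immersion
outside $w^{-1}(P)$. In the coordinates $(x,y)$ at $[0:0:1]$, the map $dw$
sends $\partial_x,\partial_y$ to $\partial_u,\partial_v$. Since $w$ is
proper and $w^{-1}(I)=\{z=0\}$, we get (1). In (2), the set $w^{-1}(q)$
consists of the points $[\sqrt s:\pm\sqrt{1-s}:0]$, at which
$\partial w/\partial\eta=(0,0,\sqrt s,\pm\sqrt{1-s})$. These two vectors
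span a complement of $T_qP$.
\end{proof}

\subsection{Gluing two copies}

By Lemma~\ref{lem:model}\,(1), there is an analytic chart
$\xi=(\xi_1,\xi_2)$ centered at $p$, with image
$\{|\xi|<3\}\subset\R^2\times\R^2$, in which $P=\{\xi_2=0\}$ and
$W=\{\xi_1=0\}$. We choose its domain disjoint from the square
$[-1,1]^2\times\{(0,0)\}$, which contains $I$. Let $M_1,M_2$ be two copies
of $S^4\setminus\{|\xi|\le1/2\}$, and identify their shells
$\{1/2<|\xi|<2\}$ by
\begin{equation}\label{eq:glue}
 (\xi_1,\xi_2)\longmapsto(\xi_2,\xi_1)/|\xi|^2 .
\end{equation}
The resulting analytic manifold $M=M_1\cup M_2$ is a connected sum of two
$4$-spheres. By (F2), it is analytically diffeomorphic to $S^4$.

The map \eqref{eq:glue} exchanges $P$ and $W$. So it glues $P\cap M_1$ to
$w^{-1}(M_2)$ along an annulus, and likewise $P\cap M_2$ to $w^{-1}(M_1)$.
This gives two compact connected surfaces $\Sigma_1$ and $\Sigma_2$. The
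inclusions of $P\cap M_i$ and the two copies of $w$ define an analytic map
\[
 h:\Sigma:=\Sigma_1\sqcup\Sigma_2\to M.
\]
Its image $Y$ satisfies $Y\cap M_i=(P\cup W)\cap M_i$ for $i=1,2$.

\begin{Proposition}\label{prop:inter}
The map $h$ is interlocked.
\end{Proposition}

\begin{proof}
By Example~\ref{ex:wild}, the arc $(s,\phi(s),0,0)$ $(-1<s<1)$ in
$P\cap M_i$ is wild in $\Sigma_i$. For $0<s<1$, the corresponding point of
$M$ has one preimage in $\Sigma_i$ and two in the other component. It is a
junction by Lemma~\ref{lem:model}\,(2).
\end{proof}

\begin{Proposition}\label{prop:mod}
There are a compact manifold $M'$, an analytic map $\pi:M'\to M$ and an
invertible ideal $\mc J$ on $M'$ such that $\pi$ is a tower over each of
$M_1$ and $M_2$, it is an isomorphism over $M\setminus Y$, and the zero set
of $\mc J$ is $\pi^{-1}(Y)$.
\end{Proposition}

\begin{proof}
Over $M_i$, we blow up first $P$ and then $\widetilde W$, which is
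nonsingular by Lemma~\ref{lem:model}\,(3). Let $\mc J_i$ be the product of
the pull-backs of the ideals of the two centers. It is invertible, and its
zero set is the inverse image of $Y\cap M_i$. In the shell $M_1\cap M_2$,
the surfaces $P$ and $W$ are nonsingular and disjoint. So there both towers
are the blowing-up along $Y$, and both $\mc J_i$ are the pull-back of the
ideal of $Y$. Hence the towers and the ideals glue.
\end{proof}

\subsection{The functions}

\begin{Theorem}\label{thm:four}
Let $L$ be a manifold of dimension $n\ge4$. There are a compact set $Z$,
contained in a coordinate ball of $L$, and a subanalytic arc-analytic
function $f:L\to\R$ that is blow-analytic near each point of $L$ but is not
blow-analytic near $Z$.
\end{Theorem}

\begin{proof}
Take $q\in M\setminus Y$. The manifold
$(M\setminus\{q\})\times S^{n-4}\cong\R^3\times(\R^{n-3}\setminus\{0\})$
can be identified with an open subset of a coordinate ball of $L$. We set
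$Z:=Y\times S^{n-4}$. Gluing $\pi\times\mathrm{id}$ to the identity map of
$L\setminus Z$, we get a proper analytic surjection $\pi_L:L'\to L$. It is
an isomorphism over $L\setminus Z$ and a tower over a neighborhood of each
point. Moreover, $\pi_L^{-1}(Z)$ is the zero set of an invertible ideal.

Let $\{g_i\}$ be local generators of this ideal. By (F2), we can write
$\log\bigl((g_i/g_j)^2\bigr)=c_i-c_j$ with analytic functions $c_i$. Then
$F:=g_i^2e^{-c_i}$ is an analytic function on $L'$ with zero set
$\pi_L^{-1}(Z)$. It is constant on the fibers of $\pi_L$, so
\[
 F=f\circ\pi_L,\qquad f^{-1}(0)=Z
\]
for a unique $f:L\to\R$. This $f$ is blow-analytic near each point. Its
graph is the image of the proper analytic map $(\pi_L,F)$, so it is
subanalytic. It is arc-analytic, because germs of arcs lift through
blowings-up.

Suppose that $f\circ\sigma$ is analytic for a tower $\sigma$ over a
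neighborhood of $Z$. This neighborhood contains $U\times S^{n-4}$ for a
connected neighborhood $U$ of $Y$. By Fubini's theorem, there is
$b\in S^{n-4}$ such that $D_\sigma$ meets $U\times\{b\}$ in a nowhere dense
set. By Lemma~\ref{lem:lift}, the function $f(\cdot,b)$ on $U$ is
blow-analytic. By Theorem~\ref{thm:crit} and Proposition~\ref{prop:inter},
it vanishes on a neighborhood of $Y$. But its zero set is the surface $Y$,
a contradiction.
\end{proof}

Taking $L=S^n$ and deleting a point outside $Z$, we get a globally
subanalytic counterexample on $\R^n$. To pass to germs, we use a cone, as
in \cite[Example 1.6]{KPar}.

\begin{Theorem}\label{thm:germ}
For $n\ge5$, there is a subanalytic arc-analytic function on $\R^n$ that is
not blow-analytic near the origin.
\end{Theorem}

\begin{proof}
Take $f$ and $Z$ from Theorem~\ref{thm:four} with $L=\R P^{n-1}$, and set
\[
 \hat f(x):=|x|^2f([x])\quad(x\ne0),\qquad\hat f(0):=0 .
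\]
The graph of $\hat f$ is the image of the subanalytic set
$\{(\rho,\omega,f([\omega]))\,;\,\rho\in\R,\ \omega\in S^{n-1}\}$ under the
map $(\rho,\omega,y)\mapsto(\rho\omega,\rho^2y)$, which is proper on that
set. So $\hat f$ is subanalytic. For an arc $\gamma\not\equiv0$, the map
$[\gamma]$ extends analytically across the zeros of $\gamma$. So $\hat f$
is arc-analytic.

Suppose that a tower $\sigma$ over a ball about the origin makes $\hat f$
analytic. For almost every small $\rho>0$, the set $D_\sigma$ is nowhere
dense in the sphere $\{|x|=\rho\}$. By Lemma~\ref{lem:lift}, the function
$\omega\mapsto f([\omega])$ is blow-analytic on $S^{n-1}$. The covering
$S^{n-1}\to\R P^{n-1}$ is trivial over a ball containing $Z$. Hence $f$ is
blow-analytic near $Z$, a contradiction.
\end{proof}

\begin{Remark}\label{rmk:mod}
No tower over a neighborhood of $Z$ factors through $\pi_L$. So the real
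analogue of Hironaka's Chow lemma fails for a map that is locally a tower.
Blow-analyticity is sometimes defined using a wider class of real
modifications (see \cite{FP}). Theorem~\ref{thm:four} shows that admitting
all maps that are locally towers strictly enlarges the class of functions.
We do not decide whether such a larger class contains every subanalytic
arc-analytic function.
\end{Remark}

\section{Blow-analyticity in dimensions at most three}

In this section we show that the dimension in Theorem~\ref{thm:four} cannot
be lowered. We follow Zariski's method of uniformizing along a valuation.
Analytic completeness now works in our favor, since it makes $S(f)$ an
analytic curve, which can be blown up globally.

\subsection{A valuative criterion}

\begin{Lemma}\label{lem:val}
Let $f$ be a subanalytic arc-analytic function on an $n$-dimensional
manifold $M$. Let $(N_\lambda,a_\lambda)$ be a directed inverse system of
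germs of $n$-dimensional manifolds, with compatible analytic maps
$\sigma_\lambda:(N_\lambda,a_\lambda)\to(M,a)$ whose Jacobians are not
identically zero. If $\varinjlim\mc O_{N_\lambda,a_\lambda}$ is a valuation
ring, then $f\circ\sigma_\lambda$ is analytic at $a_\lambda$ for some
$\lambda$.
\end{Lemma}

\begin{proof}
Finitely many of the sets $\pi_j(K_j)$ in (F3) cover a neighborhood of $a$.
Fix one such $j$, write $\pi_j$ as a sequence of local blowings-up
$U_r\to\dots\to U_0=M$, and let $K^i\subset U_i$ be the image of $K_j$.
Suppose that some $\sigma_\lambda$ has an analytic lift
$\psi:(N_\lambda,a_\lambda)\to U_i$ with $i<r$. There are two cases.

If $\psi(a_\lambda)\in K^i$, then $\psi(a_\lambda)$ lies in the open set on
which the next blowing-up is performed. The ideal of its center pulls back
to a nonzero finitely generated ideal. One generator divides the others in
the valuation ring, and hence already for some larger $\lambda$. So we
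obtain a lift to $U_{i+1}$.

If $\psi(a_\lambda)\notin K^i$, then $\psi(x)\notin K^i$ for $x$ near
$a_\lambda$. For $x$ in a dense open subset, $\psi(x)$ lies over none of the
preceding centers, so it is the only point of $U_i$ over
$\sigma_\lambda(x)$. Hence $\sigma_\lambda^{-1}(\pi_j(K_j))$ is nowhere
dense near $a_\lambda$. This remains true for all larger $\lambda$.

The second case cannot occur for all of the finitely many $j$. So some
$\sigma_\lambda$ factors through some $\pi_j$, and the assertion follows.
\end{proof}

We also need two facts about lengths.
\begin{enumerate}
\item[(L1)] If $R\to R'$ is a homomorphism of local rings with
$\mf m_RR'=\mf m_{R'}$, then $\len(R'/IR')\le\len(R/I)$ for each ideal $I$
of finite colength. This follows by tensoring a composition series with
$R'$.
\item[(L2)] (M.~Noether; see \cite[Section 14.3]{HS}.) Let $R$ be a
$2$-dimensional regular local ring with $\mf m_R=(y,z)$, and let $I$ be an
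$\mf m_R$-primary ideal of order $r$. If $T$ is the localization of
$R[z/y]$ at a maximal ideal containing $y$, then
$\len(T/y^{-r}IT)<\len(R/I)$.
\end{enumerate}

\subsection{Existence of global blowings-up}

\begin{Theorem}\label{thm:three}
Every subanalytic arc-analytic function $f$ on a manifold of dimension
$n\le3$ is blow-analytic.
\end{Theorem}

\begin{proof}
Suppose that $f$ is not blow-analytic near a compact set $K$. For towers
over neighborhoods of $K$, we write $\sigma\le\sigma'$ if $\sigma'$ factors
analytically through $\sigma$. The factorization is unique, and the
relation is directed by Lemma~\ref{lem:lift}. The sets
$S(f\circ\sigma)\cap\sigma^{-1}(K)$ are compact and non-empty, and they form
an inverse system. So we can choose compatible points
\begin{equation}\label{eq:bad}
 a_\sigma\in S(f\circ\sigma)\cap\sigma^{-1}(K).
\end{equation}
Let $(\mc O_\sigma,\mf m_\sigma)$ be the ring of analytic germs at
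$a_\sigma$. The transition homomorphisms are local and injective, so
$A:=\varinjlim\mc O_\sigma$ is a local domain. We call two elements of $A$
\emph{comparable} if one divides the other. By Lemma~\ref{lem:val}, we reach
a contradiction once we show that any two elements are comparable.

We call an element of $A$ \emph{global} if it is the germ of an analytic
function on the whole domain of some tower. By (F1), any two global
elements are comparable. By (F2), there is a coordinate system centered at
$a_\sigma$ that consists of global elements.

\smallskip
\emph{Step 1: a prime ideal.}
Choose a valuation $\nu$ of the fraction field of $A$ whose ring dominates
$A$. If $g,h$ are comparable and $\nu(g)\le\nu(h)$, then $g$ divides $h$.
Let $e_\sigma>0$ be the least value of $\nu$ on $\mf m_\sigma$; it is
non-increasing in $\sigma$. We write $e\gg e'$ if $e>ke'$ for all positive
integers $k$.

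There is no chain $\sigma_1\le\dots\le\sigma_4$ with
$e_{\sigma_1}\gg\dots\gg e_{\sigma_4}$. Otherwise the four prime ideals
$\{g\in\mc O_{\sigma_4}\,;\,\nu(g)\gg e_{\sigma_i}\}$ and
$\mf m_{\sigma_4}$ would form a strict chain of length four. So there is
$\sigma_0$ such that the prime ideal
\[
 \mf q:=\{g\in A\,;\,\nu(g)\gg e_\sigma\}
\]
is independent of $\sigma\ge\sigma_0$. From now on we consider only such
$\sigma$. We set $\mf q_\sigma:=\mf q\cap\mc O_\sigma$, and let $R_\sigma$
be the localization of $\mc O_\sigma$ at $\mf q_\sigma$. Since
$\mf q_\sigma\ne\mf m_\sigma$, this is a regular local ring of dimension at
most $n-1$.

\smallskip
\emph{Step 2: an element $g\notin\mf q$ is comparable with every $h\in A$.}
If $\nu(h)<\nu(g)$, then $h\notin\mf q$ and we may exchange the two. So we
assume $\nu(g)\le\nu(h)$. Choose $\sigma$ with $g,h\in\mc O_\sigma$, and $k$
with $ke_\sigma>\nu(g)$. Let $g_0,h_0$ be the Taylor polynomials of $g,h$ of
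degree $k-1$ in global coordinates. They are global, and
$\nu(g_0)=\nu(g)\le\nu(h_0)$. Hence $g_0$ divides $h_0$ in $A$. For the same
reason, $g_0$ divides each monomial of degree $k$ in these coordinates,
with a non-unit quotient. Thus $g/g_0$ is a unit of $A$, and $g_0$ divides
$h$.

\smallskip
\emph{Step 3: an invariant.}
Suppose now that $g,h\in A$ are not comparable, and consider only $\sigma$
with $g,h\in\mc O_\sigma$. The ideal $(g,h)R_\sigma$ is not principal.
Otherwise we would have, say, $bh=cg$ with $b,c\in A$ and $b\notin\mf q$.
Then $b,c$ would be comparable by Step~2, and so would $g,h$. It follows
that $n=3$ and that $\dim R_\sigma=2$ for every $\sigma$. Since $R_\sigma$
is factorial, $(g,h)R_\sigma$ is the product of a principal ideal and a
uniquely determined ideal $I_\sigma$ of finite colength $\ell_\sigma$. We
choose $\sigma$ so that $\ell_\sigma$ is minimal.

\smallskip
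\emph{Step 4: blowing up points.}
Let $\sigma'$ be obtained from $\sigma$ by blowing up $a_\sigma$. Choose
coordinates $(t,y,z)$ centered at $a_\sigma$ such that
$(t,y_1,z_1):=(t,y/t,z/t)$ are coordinates centered at $a_{\sigma'}$. Then
$\nu(t)=e_\sigma$, so $t\notin\mf q$. Hence the $1$-dimensional domain
$D':=\mc O_{\sigma'}/\mf q_{\sigma'}$ is finite over $\R\{t\}$, and
$\mf q_{\sigma'}$ contains Weierstrass polynomials in $y_1$ and in $z_1$
over $\R\{t\}$. Division by these two polynomials has two consequences.

First, $\mf q_{\sigma'}$ is generated by elements of $\R\{t\}[y_1,z_1]$.
After multiplication by a power of $t$, they belong to $\mf q_\sigma$. So
(L1) applies to $R_\sigma\to R_{\sigma'}$ and gives
$\ell_{\sigma'}\le\ell_\sigma$. We may therefore blow up points freely
without losing minimality.

Second, $D'=D[y/t,z/t]$ is a finite birational extension of
$D:=\mc O_\sigma/\mf q_\sigma$. The normalization of $D$ is a finite
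$D$-module, so after finitely many repetitions we have $D'=D$. The maximal
ideal of $D$ is then generated by $t$, and $D$ is regular. So we may assume,
after changing coordinates, that
\begin{equation}\label{eq:axis}
 \mf q_\sigma=(y,z).
\end{equation}
Now $\nu(y),\nu(z)\gg\nu(t)$. Hence after $k$ further blowings-up of the
chosen points, the chosen point is the origin of the chart
$(t,y/t^k,z/t^k)$, and \eqref{eq:axis} holds in that chart.

\smallskip
\emph{Step 5: the $t$-axis extends to a global center.}
The set $S:=S(f\circ\sigma)$ contains the germ of the $t$-axis. Otherwise,
being subanalytic, it would miss a short open half of that axis. By
Lemma~\ref{lem:horn}, finitely many of the blowings-up just described would
then make $f$ analytic at the chosen point, contrary to \eqref{eq:bad}.

By (F4), $S$ is closed and subanalytic of dimension one. So outside a
discrete set it is a nonsingular curve, and near each point it consists of
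finitely many half-branches. Each half-branch has a primitive Puiseux
parametrization, and analytic completeness puts the opposite half in $S$ as
well. Thus, apart from isolated points, $S$ is locally a finite union of
full analytic branches. After shrinking the neighborhood of $K$, finitely
many blowings-up of points make these branches nonsingular and disjoint. By
Step~4, we may therefore assume that the germ of the $t$-axis in
\eqref{eq:axis} is the germ of a closed nonsingular curve $C$.

\smallskip
\emph{Step 6: blowing up $C$.}
Let $\sigma'$ be the resulting tower. After a linear change of $(y,z)$, we
have coordinates $(t,y,z_1)$ centered at $a_{\sigma'}$, where $z_1=z/y$. The
prime ideal $\mf q_{\sigma'}$ has height two, and contains $y$ but not $t$.
So $\mf q_{\sigma'}=(y,p)$ for a Weierstrass polynomial
$p\in\R\{t\}[z_1]$. The maximal ideal of $R_{\sigma'}$ contracts to a prime
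ideal of $R_\sigma[z_1]$ containing $y$ and $p$, which is therefore
maximal. Let $T$ be the localization at it. Then (L2) applies to
$R_\sigma\to T$, and (L1) applies to $T\to R_{\sigma'}$. If $r$ is the order
of $I_\sigma$, we get $I_{\sigma'}=y^{-r}I_\sigma R_{\sigma'}$ and
\[
 \ell_{\sigma'}\le\len(T/y^{-r}I_\sigma T)<\ell_\sigma .
\]
This contradicts minimality. So any two elements of $A$ are comparable, as
required.
\end{proof}

\subsection{Zero sets of arc-analytic functions}

\begin{Corollary}\label{cor:zero}
There is a compact $2$-dimensional analytic subset $X$ of $S^3$ such that
every subanalytic arc-analytic function on $S^3$ vanishing on $X$ is
identically zero. In particular, $X$ is semianalytic and arc-symmetric, but
is not the zero set of such a function.
\end{Corollary}

\begin{proof}
With coordinates $(s,t,u)$ on $\R^3$, let $X$ be the union of the sphere
$\Sigma:=\{u=0\}\cup\{\infty\}$ and
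\[
 V:=\{(x/2,\ \phi(x/2)+yz,\ z)\,;\,x^2+y^2+z^2=1\}.
\]
On the neighborhood $\{s>-1\}$ of the compact set $V$, the set $X$ is
defined by
\[
 u\bigl((t-\phi(s))^2-u^2(1-4s^2-u^2)\bigr)=0 .
\]
So $X$ is a closed analytic subset of $S^3$.

Suppose that $f\not\equiv0$ is subanalytic, arc-analytic and zero on $X$.
By Theorem~\ref{thm:three}, $f\circ\sigma$ is analytic for a tower
$\sigma:N\to S^3$. Blowing up a hypersurface changes nothing, so we may
assume that the centers have dimension at most one. Using (F1), we lift the
inclusion of $\Sigma$ step by step to a map $h':\Sigma'\to N$, where
$\Sigma'\to\Sigma$ is a tower. At each step the map is an immersion on a
dense set, so the inverse image of the center is a proper analytic subset.

Let $m$ be the least order of $f\circ\sigma$ at a point of $h'(\Sigma')$.
By Example~\ref{ex:wild} and Lemma~\ref{lem:wild}, there is a point
$q=(s,\phi(s),0)$ with $|s|<1/2$ whose successive lifts avoid all the
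centers, and at whose last lift the order of $f\circ\sigma$ is $m$. Then
$f$ is analytic near $q$, has order $m$ at $q$, and has order at least $m$
along $\{u=0\}$. So $f$ is $u^m$ times a unit near $q$. This is impossible,
because $V\setminus\Sigma$ accumulates at $q$.
\end{proof}

Combining Theorems~\ref{thm:four} and \ref{thm:three}, we arrive at the
answer to Kurdyka's conjecture.

\begin{Theorem}
Let $M$ be a non-empty real analytic manifold. Every subanalytic
arc-analytic function on $M$ is blow-analytic if and only if $\dim M\le3$.
\end{Theorem}

For germs, Theorems~\ref{thm:germ} and \ref{thm:three} leave only the case
of four variables undecided.

\appendix
\section{A property of arc-analytic functions}

This appendix proves the lemma used in Step~5 above. For related
statements, see \cite[Section 3]{KPar}.

\begin{Lemma}\label{lem:horn}
Let $f$ be subanalytic and arc-analytic near $0\in\R^3$, and analytic at
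$(t,0,0)$ for all small $t>0$. Then $f(t,t^dy,t^dz)$ is analytic at the
origin for some integer $d\ge0$.
\end{Lemma}

\begin{proof}
Let $\mu(t,\xi,\eta):=(t,t\xi,\xi\eta)$. Its $k$-th iterate pulls the
monomial $t^i\xi^j\eta^l$ back to
\[
 t^{i+kj+cl}\,\xi^{j+kl}\,\eta^l\qquad\bigl(c:=k(k-1)/2\bigr).
\]
If $(l,j,i)\in\mathbf Z^3$ is lexicographically positive, these exponents
are non-negative and not all zero for large $k$. The monomials occurring in
a nonzero convergent series generate the same ideal as finitely many of
them. So for large $k$ the series pulls back to a monomial times a unit.
Likewise, of any two monomials, one eventually divides the other. Hence the
direct limit of $\R\{t,\xi,\eta\}$ under $\mu^*$ is a valuation ring.

We apply Lemma~\ref{lem:val} to the maps $\mu^k$ followed by
$(t,\xi,\eta)\mapsto(t,\xi\eta,\eta)$. It shows that, for some $k$,
\[
 f(t,\ t^{k+c}\xi^{k+1}\eta,\ t^c\xi^k\eta)
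 =\sum_{m,l\ge0}F_{m,l}(t)\,\xi^m\eta^l
\]
is analytic at the origin. The $F_{m,l}$ are holomorphic on a common disc,
on which $|F_{m,l}|\le B^{1+m+l}$ for a constant $B\ge1$. For small $t>0$,
let $f_{j,l}(t)$ be the coefficient of $y^jz^{l-j}$ in the Taylor series of
$f(t,\cdot,\cdot)$ at $(0,0)$. Comparing coefficients, we get
\[
 t^{kj+cl}f_{j,l}(t)=F_{j+kl,\,l}(t)\qquad(0\le j\le l).
\]
We set $d:=k+c$. By the bound on $F_{m,l}$, the series
\[
 G(t,y,z):=\sum_{0\le j\le l}t^{k(l-j)}F_{j+kl,\,l}(t)\,y^jz^{l-j}
\]
defines an analytic function on a ball about the origin. It agrees with
$f(t,t^dy,t^dz)$ near $(t,0,0)$ for each small $t>0$. Both functions are
arc-analytic on a small ball, so they coincide there.
\end{proof}

\end{document}
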